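\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Local Smoothing for All Times]{Local Smoothing for All Times: Rigidity and Classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In Euclidean space, local smoothing for the wave equation is a statement about all time scales, and in that form it implies the Bochner--Riesz conjecture. We classify the closed Riemannian manifolds on which these two statements remain true, leaving aside only the two-sphere and the projective plane. Either statement forces the sectional curvature to be constant and nonnegative. The converse follows from the Euclidean local smoothing estimate, which is known in dimension two and has been announced in all dimensions. We also show that local smoothing for all times at a single exponent $p>2$ implies a Bochner theorem: the first Betti number is at most the dimension, with equality only if the metric is flat.
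\end{abstract}

\maketitle

\section{Introduction}

Local smoothing concerns the size of a wave at a typical time rather than at a prescribed one. Let $(M,g)$ be $\R^n$ or a closed Riemannian manifold of dimension $n\geq2$, and put
\[
P=\sqrt{-\Delta_g},\qquad p_n=\frac{2n}{n-1}.
\]
At a fixed time, $e^{itP}$ costs $(n-1)|\frac12-\frac1p|$ derivatives in $L^p$. Sogge \cite{Sogge1991} conjectured that on $\R^n$ an average in time recovers almost $1/p$ of them when $p\geq p_n$. The decisive case is $p=p_n$, where the conjecture says that almost nothing is lost:
\begin{equation}\label{eq:euclid}
\|e^{it\sqrt{-\Delta}}F\|_{L^{p_n}(\R^n\times[1,2])}
\lesssim_\varepsilon\|F\|_{L^{p_n}_\varepsilon(\R^n)}
\qquad\text{for every }\varepsilon>0.
\end{equation}

Guth, Wang, and Zhang \cite{GWZ} proved \eqref{eq:euclid} for $n=2$, and Gao, Liu, Miao, and Xi \cite{GLMX} extended it to all closed surfaces. For $n\geq3$, the examples of Minicozzi and Sogge \cite{MS} show that the range of $p$ is smaller on some manifolds. Decoupling gives the sharp gain on every manifold for $p\geq2(n+1)/(n-1)$ \cite{BD,BHS}. Gan, He, Li, and Wu \cite{GHLW} reached the Minicozzi--Sogge exponent in odd dimensions, and Wang \cite{Wang} improved their range in even dimensions. A proof of \eqref{eq:euclid} for every $n$ has been announced by OpenAI \cite{OpenAI}; see \cite{WangNote} for an exposition.

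These results concern a bounded time interval. On $\R^n$ this is no restriction. By scaling, \eqref{eq:euclid} says that for $p=p_n$ and $f$ of frequency comparable to $\lambda$,
\begin{equation}\label{eq:alltimes}
\Bigl(\frac1T\int_0^T\|e^{itP}f\|_p^p\,dt\Bigr)^{1/p}
\lesssim_\varepsilon(1+\lambda T)^\varepsilon\|f\|_p
\qquad\text{for all }T>0.
\end{equation}
It is this form that yields the Bochner--Riesz conjecture, according to which the means
\[
S_\lambda^\delta=(1-P^2/\lambda^2)_+^\delta
\]
are uniformly bounded on $L^p$ whenever $\delta>\max\{n|\frac12-\frac1p|-\frac12,0\}$.

A closed manifold has no scaling. Sogge \cite{Sogge1987} proved the Bochner--Riesz bounds on every closed manifold for $p\geq2(n+1)/(n-1)$, and he obtained the full range on the round two-sphere \cite{Sogge1986}. Flat tori are covered by transference from $\R^n$. Guth, Hickman, and Iliopoulou \cite[Section~1.2]{GHI} observed that sharp short-time estimates do not appear to enlarge Sogge's range, and that global geometric information seems to be needed. We ask which closed manifolds obey the Euclidean estimates in full.

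\subsection{A classification at the critical exponent}
Suppose that $M$ is not diffeomorphic to $S^2$ or $\R P^2$. We prove that if \eqref{eq:alltimes} holds for $p=p_n$, or if merely the Bochner--Riesz conjecture holds on $M$, then
\begin{center}
\emph{$M$ is flat or has constant positive sectional curvature.}
\end{center}
For every other metric, both estimates fail by a power that depends only on $n$ (Theorem~\ref{thm:gap}). Conversely, \eqref{eq:euclid} implies both estimates on all flat and spherical space forms (Theorem~\ref{thm:sufficiency}). In particular, the Carleson--Sj\"olin theorem \cite{CS} holds on a Riemannian two-torus if and only if the torus is flat.

One part of the obstruction is local and essentially known. Dai, Gong, Guo, and Zhang \cite{DGGZ} showed that the distance function satisfies Bourgain's condition \cite{Bourgain} only in constant curvature, and they deduced that Carleson--Sj\"olin operators can fail the Euclidean bounds otherwise. Our local step is a version of their result. It gives no information in constant curvature or on surfaces, where \cite{GLMX} shows that there is no local obstruction.

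The main difficulty is posed by metrics whose geodesic flow is not chaotic. For instance, a torus of revolution whose shortest parallel is degenerate is integrable and need not have any hyperbolic closed geodesic.

\subsection{Rigidity near $p=2$}
Our second result uses \eqref{eq:alltimes} at a single exponent $p>2$, which may be arbitrarily close to $2$. We show that this hypothesis has the classical topological consequences of nonnegative Ricci curvature. The fundamental group is virtually nilpotent, the first Betti number is at most $n$, and it equals $n$ only if the metric is flat (Theorem~\ref{thm:bochner}). Thus no nonflat torus, of any dimension, satisfies \eqref{eq:alltimes} for any $p>2$.

The mechanism is as follows. Each class in $H^1(M;\R)$ of unit stable norm has a viscosity solution of the eikonal equation $|\nabla b|=1$. Its gradient flow is injective almost everywhere. If $b$ has a singularity, then an open set of rays never returns to its starting region. Since $M$ has finite volume, the cross-section of this bundle of rays is integrable in time. A wave that follows the bundle therefore stays focused at most times, contrary to \eqref{eq:alltimes}. If no solution has a singularity, we apply the Borsuk--Ulam theorem and the argument by which Burago and Ivanov \cite{BI} proved the Hopf conjecture.

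Related rigidity theorems characterize flat tori by polynomial entropy \cite{BL} and, in the quantum integrable setting, by boundedness of eigenfunctions \cite{TZ}. The relation between invariant Lagrangian graphs and the absence of conjugate points is studied in \cite{AABZ}.

We do not classify the metrics on $S^2$ and $\R P^2$, and we do not improve the short-time range of \cite{GHLW,Wang}. The rigidity theorems do not use \cite{OpenAI}. It is needed only for the converse in dimensions $n\geq3$.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} contains the definitions, the statements, and the facts that we quote. The rigidity theorems are proved in Section~\ref{sec:rigidity} and the converse in Section~\ref{sec:sufficiency}.

\subsection*{Notation and parameters}
Manifolds are smooth and connected, and geodesics have unit speed. We put $d=n-1$ and write $\phi_t$ for the geodesic flow on the unit tangent bundle $SM$. Implicit constants may depend on $M$, $p$, and fixed auxiliary data. The exponent $C$ in $\Lambda^C$ depends only on $n$. Our Fourier transform is $\widehat k(s)=\int k(t)e^{-its}\,dt$. We use freely that $m(P/\lambda)$ is uniformly bounded on $L^p$, $1<p<\infty$, if $m\in C_c^\infty(\R)$ \cite{SeegerSogge}.

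\subsection*{AI Declaration}
This paper, including its proofs, was produced by an AI system (Claude).

\section{Preliminaries and statements of the results}\label{sec:prelim}

\subsection{Two exponents}
From now on $M$ is closed.

\begin{definition}
Let $2\leq p<\infty$. We denote by $\sigma_M(p)$ the infimum of those $\sigma\geq0$ for which
\begin{equation}\label{eq:sigma}
\Bigl(\frac1T\int_0^T\|e^{itP}f\|_p^p\,dt\Bigr)^{1/p}
\lesssim(1+\lambda T)^\sigma\|f\|_p
\end{equation}
for all $\lambda\geq1$, all $T>0$, and all $f=1_{[\lambda/2,2\lambda]}(P)f$. We denote by $\delta_M(p)$ the infimum of those $\delta>0$ for which $\sup_{\lambda>0}\|S^\delta_\lambda\|_{p\to p}<\infty$.
\end{definition}

By complex conjugation, \eqref{eq:sigma} also holds for negative times. By interpolation with $L^2$, the function $\delta_M$ is nondecreasing. The Bochner--Riesz conjecture on $M$ is equivalent to $\delta_M(p_n)=0$, by duality and the usual interpolation with $p=2$ and with the bound for $p=\infty$ in \cite{Sogge1987}.

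Put $\|m\|_*=\sup_s(1+|s|)^5(|m(s)|+|m'(s)|+|m''(s)|)$.

\begin{lemma}\label{lem:multiplier}
We have $\delta_M(p)\leq\sigma_M(p)$. If $\delta_M(p)<\delta<1$, then
\begin{equation}\label{eq:multiplier}
\|m(T(P-\lambda))\|_{p\to p}\lesssim(\lambda T)^\delta\|m\|_*
\qquad(\lambda,T\geq1).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\beta\in C_c^\infty((\frac12,2))$ equal to $1$ on $[\frac34,\frac32]$. On $s\geq0$, write $(1-s^2)_+^\delta=m_0(s)+m_1(s)$, where $m_0$ is smooth and $m_1$ is supported in $[\frac34,1]$ with $|\widehat{m_1}(t)|\lesssim(1+|t|)^{-1-\delta}$. Then
\[
m_1(P/\lambda)f=\frac1{2\pi}\int\lambda\widehat{m_1}(\lambda t)\,e^{itP}\beta(P/\lambda)f\,dt.
\]
By \eqref{eq:sigma}, the range $1+\lambda|t|\sim2^j$ contributes $O(2^{j(\sigma-\delta)}\|f\|_p)$. This proves the first claim.

For the second, decrease $\delta$ if necessary so that the $S^\delta_\mu$ are uniformly bounded. Composing with a smooth multiplier gives $\|(\mu-P)_+^\delta\|_{p\to p}\lesssim\mu_+^\delta$. Let
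\[
G(\mu)=\int_\mu^\infty m''(s)(s-\mu)^{-\delta}\,ds.
\]
Then $|G(\mu)|\lesssim\|m\|_*(1+|\mu|)^{-2-\delta}$; for negative $\mu$, integrate by parts twice in the range $s>\mu/2$. Moreover, $m(s)=c_\delta\int G(\mu)(\mu-s)_+^\delta\,d\mu$. Hence
\[
m(T(P-\lambda))=c_\delta T^\delta\int G(\mu)(\lambda+\mu/T-P)_+^\delta\,d\mu,
\]
and \eqref{eq:multiplier} follows.
\end{proof}

\subsection{Statements of the results}
The first theorem applies to $p=p_n$, since $p_n>2+2/n$.

\begin{theorem}\label{thm:gap}
For $n\geq2$ and $2+\frac2n<p<\infty$ there is $c(n,p)>0$ with the following property. Let $M$ be a closed Riemannian $n$-manifold that is not diffeomorphic to $S^2$ or $\R P^2$. If $\delta_M(p)<c(n,p)$, then $M$ has constant nonnegative sectional curvature.
\end{theorem}

\begin{theorem}\label{thm:bochner}
For $n\geq2$ and $2<p<\infty$ there is $c'(n,p)>0$ with the following property. Let $M$ be a closed Riemannian $n$-manifold with $\sigma_M(p)<c'(n,p)$. Then $\pi_1(M)$ has a nilpotent subgroup of finite index, and every finite cover $N$ of $M$ satisfies:
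\begin{enumerate}
\item[(i)] each class in $H^1(N;\R)$ contains a continuous closed form of constant length;
\item[(ii)] $b_1(N)\leq n$;
\item[(iii)] if $b_1(N)=n$, then the metric is flat.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:sufficiency}
Suppose that \eqref{eq:euclid} holds in dimension $n$. Then $\sigma_M(p_n)=0$ for every closed $n$-manifold $M$ of constant nonnegative sectional curvature.
\end{theorem}

Together with Lemma~\ref{lem:multiplier}, Theorems~\ref{thm:gap} and~\ref{thm:sufficiency} give the classification.

\begin{corollary}\label{cor:classification}
Let $M$ be a closed Riemannian $n$-manifold that is not diffeomorphic to $S^2$ or $\R P^2$. Consider the following statements:
\begin{enumerate}
\item[(a)] the local smoothing estimate \eqref{eq:alltimes} holds on $M$ for $p=p_n$;
\item[(b)] the Bochner--Riesz conjecture holds on $M$;
\item[(c)] $M$ has constant nonnegative sectional curvature.
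\end{enumerate}
Then {\rm(a)} implies {\rm(b)}, and {\rm(b)} implies {\rm(c)}. The three statements are equivalent for $n=2$, and in every dimension in which \eqref{eq:euclid} holds.
\end{corollary}

Some Euclidean input is unavoidable in the last assertion, because (b) implies the Euclidean Bochner--Riesz conjecture by transplantation \cite{KST}.

\subsection{Jacobi matrices}\label{subsec:jacobi}
Let $\gamma$ be a geodesic with a parallel orthonormal normal frame $E_1,\dots,E_d$. Let $R(t)$ be the symmetric matrix of the curvature operator $R(\cdot,\gamma')\gamma'$ in this frame. A \emph{Jacobi matrix} is a real $d\times d$ solution of $A''+RA=0$. We impose no symmetry condition on $A^TA'$.

Let $X,Y$ be the Jacobi matrices with $X(0)=Y'(0)=\Id$ and $X'(0)=Y(0)=0$. The matrix
\[
\mathcal M_\gamma(t)=\begin{pmatrix}X(t)&Y(t)\\X'(t)&Y'(t)\end{pmatrix}
\]
is symplectic. We put
\[
L(T)=\sup_\gamma\sup_{|t|\leq T}\|\mathcal M_\gamma(t)\|.
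\]
For $|t|\leq T$, the map $\phi_t$ is $L(T)$-Lipschitz in the Sasaki metric.

Given a Jacobi matrix $A$, define
\begin{equation}\label{eq:width}
\Sigma=XX^T+YY^T+AA^T,\qquad w=(\det\Sigma)^{1/2}.
\end{equation}
The function $w$ will be the cross-section of a beam along $\gamma$. If $A=\nu A_0$ with $\nu\geq1$, and if $\|X\|,\|Y\|,\|A_0\|\leq L$ at some time, then expanding the determinant gives, at that time,
\begin{equation}\label{eq:classical}
\nu^d|\det A_0|\leq w\lesssim\nu^d\bigl(|\det A_0|+\nu^{-1}L^d\bigr).
\end{equation}

\subsection{Solutions of the eikonal equation}
Let $N$ be a closed Riemannian manifold with universal cover $\widetilde N$. Choose smooth closed forms $\omega_c$ that represent the classes $c\in H^1(N;\R)$ and depend linearly on $c$. The stable norm is
\[
\alpha(c)=\inf_{u\in C^\infty(N)}\|\omega_c+du\|_\infty.
\]
Let $\alpha(c)=1$. A \emph{solution in the class $c$} is a viscosity solution $b$ of $|\nabla b|=1$ on $\widetilde N$ that is the sum of a primitive of $\omega_c$ and a continuous function on $N$. A geodesic $\gamma$ is \emph{calibrated} if $b(\gamma(t))=b(\gamma(0))-t$ for all $t\geq0$. We quote the following facts from weak KAM theory, applied to the Hamiltonian $\frac12|\omega_c+\xi|^2$.

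\begin{lemma}[{\cite{Fathi1997,FathiBook}}]\label{lem:kam}
Solutions exist in every class with $\alpha(c)=1$, and they have the following properties.
\begin{enumerate}
\item[(i)] They are $1$-Lipschitz and uniformly semiconcave. Every point is the initial point of a calibrated geodesic.
\item[(ii)] If $\gamma$ is calibrated, then $b$ is differentiable at $\gamma(t)$ for $t>0$. If $t\geq0$ and $b$ is differentiable at $\gamma(t)$, then $\gamma'(t)=-\nabla b(\gamma(t))$.
\item[(iii)] The minimum of two solutions in the class $c$ is a solution in that class. So is a locally uniform limit of solutions in classes $c_j\to c$.
\end{enumerate}
\end{lemma}

\section{Rigidity: proofs of Theorems~\ref{thm:gap} and~\ref{thm:bochner}}\label{sec:rigidity}

\subsection{Transference to a geodesic}
We first turn estimates on $M$ into weighted inequalities on the line. The tool is the Gaussian beam construction \cite{Ralston}, with all constants tracked polynomially. Our beams take values in a Hilbert space $\cH$. This causes no loss: by the Marcinkiewicz--Zygmund theorem, an operator between $L^p$ spaces extends to $\cH$-valued functions with the same norm.

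Fix $r_0\in(0,1)$, small compared with the injectivity radius, such that for every geodesic the Fermi map
\[
\Phi(t,y)=\exp_{\gamma(t)}\Bigl(\sum y_jE_j(t)\Bigr)
\]
is an embedding on each set $[t_0-r_0,t_0+r_0]\times\{|y|\leq r_0\}$.

Let $\gamma$, $A$, and $w$ be as in Section~\ref{subsec:jacobi}, and let $I$ be an interval containing $0$. Let $\Lambda$ be a sufficiently large number that bounds $|I|$ and the norms of $X,Y,A,X',Y',A'$ on $I$. We call $a\in C_c^\infty(I)$ \emph{admissible} if $\|a\|_{C^3}\lesssim\Lambda^{12}$. We call it \emph{separated} if
\begin{equation}\label{eq:separated}
\dist(\gamma'(t),\pm\gamma'(s))\geq\Lambda^{-1}
\qquad(t,s\in\supp a,\ |t-s|\geq r_0).
\end{equation}
This condition is vacuous if $\supp a$ has diameter less than $r_0$. Put $\kappa=\frac d2(\frac12-\frac1p)$, where $2<p<\infty$.

\begin{lemma}\label{lem:beam}
There is $C_1=C_1(n)\geq1$ such that, for $\lambda=\Lambda^{C_1}$, there is a linear map $a\mapsto u_a\in C^\infty(M;\cH)$ with the following properties for admissible $a$.
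\begin{enumerate}
\item[(i)] $\|(P-\lambda)u_a\|_2\leq\lambda^{1/4}$. If $a(\cdot-t)$ is supported in $I$, then
\[
\|e^{-it(P-\lambda)}u_a-u_{a(\cdot-t)}\|_2\leq\lambda^{-1/4}.
\]
\item[(ii)] If $a$ is separated, there is $f$ with $\|f-u_a\|_2\leq\lambda^{-1/9}$ and
\[
\|f\|_p\lesssim\lambda^\kappa\Bigl(\int|a|^pw^{1-p/2}\,dt\Bigr)^{1/p}.
\]
\item[(iii)] Suppose that $a$ is separated and that $|a|\geq1$ on an interval $I_1$ with $|I_1|\geq\Lambda^{-4}$. Then every $F$ with $\|F-u_a\|_2\leq\lambda^{-1/10}$ satisfies
\[
\|F\|_p\gtrsim\lambda^\kappa|I_1|^{1/p}\bigl(\sup_{I_1}w\bigr)^{1/p-1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The transverse profile.} Let $Z=X+iY$. The Wronskian identity $Z^*Z'-(Z')^*Z=2i\Id$ shows that $Z$ is invertible and that $\|Z^{-1}\|\leq2\Lambda$ on $I$. The matrix $\Gamma=Z'Z^{-1}$ is symmetric, and
\[
\Gamma'+\Gamma^2+R=0,\qquad(\operatorname{Im}\Gamma)^{-1}=ZZ^*=XX^T+YY^T.
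\]
Hence $v_0(t,z)=\pi^{-d/4}(\det Z)^{-1/2}e^{i\Gamma z\cdot z/2}$ solves
\begin{equation}\label{eq:paraxial}
i\partial_tv=\tfrac12\bigl(-\Delta_z+R(t)z\cdot z\bigr)v.
\end{equation}
For $\zeta\in\R^d$ put $J=A\zeta$. Since $J''=-RJ$, differentiation shows that
\[
v(t,z;\zeta)=e^{i(J'\cdot z-J\cdot J'/2)}v_0(t,z-J)
\]
also solves \eqref{eq:paraxial}. We regard $v$ as a function with values in $\cH=L^2(\pi^{-d/2}e^{-|\zeta|^2}d\zeta)$.

The function $|v(t,\cdot)|_\cH^2$ is a convolution of two Gaussians. It is the centered Gaussian probability density with covariance $\Sigma(t)/2$. Therefore $\|v(t)\|_p^p\sim w(t)^{1-p/2}$, and half of the $L^2$ mass lies in an ellipsoid $\mathcal E_t\subset\{|z|\lesssim\Lambda\}$ of volume $\sim w(t)$. Also,
\begin{equation}\label{eq:moments}
\|z^\alpha\partial_z^\beta v(t)\|_2\lesssim\Lambda^C
\qquad(t\in I,\ |\alpha|+|\beta|\leq4).
\end{equation}

\emph{The beam.} Let $\chi$ be a cutoff supported in the unit ball and equal to $1$ on the ball of radius $1/2$. Define
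\[
U_a(t,y)=a(t)e^{i\lambda t}\lambda^{d/4}v(t,\lambda^{1/2}y)\chi(\lambda^{1/4}y),
\qquad
u_a(x)=\sum_{\Phi(t,y)=x}U_a(t,y).
\]
Summation over the fibers of $\Phi$ intertwines the Laplacians of $\Phi^*g$ and $g$. On functions supported in $I\times\{|y|\leq r_0\}$, it has $L^2$ norm $O(\Lambda)$.

In Fermi coordinates, uniformly in $t$,
\[
g^{tt}=1+R(t)y\cdot y+O(|y|^3),\qquad g^{tj}=O(|y|^2),\qquad g^{jk}=\delta_{jk}+O(|y|^2),
\]
and the first order coefficients of the Laplacian are $O(|y|)$. With $z=\lambda^{1/2}y$, we obtain
\[
(\Delta+\lambda^2)U_a=e^{i\lambda t}\lambda^{d/4}
\Bigl[\lambda a\chi\bigl(2i\partial_tv+\Delta_zv-(Rz\cdot z)v\bigr)+2i\lambda a'\chi v+\mathcal R\Bigr],
\]
where
\[
|\mathcal R|\lesssim\lambda^{1/2}\|a\|_{C^2}\sum_{|\alpha|+|\beta|\leq4}|z^\alpha\partial_z^\beta v|.
\]
Here we expressed the time derivatives in $\mathcal R$ through \eqref{eq:paraxial}, and we used that $|z|\gtrsim\lambda^{1/4}$ wherever a derivative falls on the cutoff. The first term in the bracket vanishes. Thus, with $H=(P^2-\lambda^2)/(2\lambda)$, the bound \eqref{eq:moments} gives
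\[
\|Hu_a-u_{-ia'}\|_2\lesssim\Lambda^C\lambda^{-1/2}.
\]
The same computation for $a'$ gives $\|Hu_{-ia'}\|_2\lesssim\Lambda^C$. Since
\[
P-\lambda=\frac{2\lambda}{P+\lambda}H,
\qquad
\frac{2\lambda}{P+\lambda}-1=-\frac{2\lambda}{(P+\lambda)^2}H,
\]
it follows that $\|(P-\lambda)u_a-u_{-ia'}\|_2\lesssim\Lambda^C\lambda^{-1/2}$. Apply this to the translates of $a$ and integrate the $s$-derivative of $e^{-i(t-s)(P-\lambda)}u_{a(\cdot-s)}$. For large $C_1$ we obtain (i).

\emph{Self-intersections.} Let $a$ be separated and $r=\lambda^{-1/4}$. Let $B$ be the set of $t\in\supp a$ for which some $s\in\supp a$ satisfies
\[
|s-t|\geq r_0,\qquad\dist(\gamma(s),\gamma(t))\leq2r.
\]
Divide $I$ into $O(\Lambda)$ intervals of length at most $r_0/4$. Suppose that $t_1<t_2$ are points of $B$ in one interval, and that the corresponding $s_1,s_2$ also lie in one interval. The vectors
\[
(t_2-t_1)\gamma'(t_1)=\exp_{\gamma(t_1)}^{-1}\gamma(t_2),
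\qquad
(s_2-s_1)\gamma'(s_1)=\exp_{\gamma(s_1)}^{-1}\gamma(s_2)
\]
are then $O(r)$ apart. Hence, for one choice of sign, $\dist(\gamma'(t_1),\pm\gamma'(s_1))\lesssim r/(t_2-t_1)$. By \eqref{eq:separated}, $t_2-t_1\lesssim\Lambda r$. Summing over pairs of intervals gives
\[
|B|\lesssim\Lambda^3\lambda^{-1/4}.
\]
If $(t,y)\in\supp U_a$ and $t\notin B$, then $(t,y)$ is the only preimage of $\Phi(t,y)$ in $\supp U_a$.

\emph{Conclusion.} Define $f$ like $u_a$, with $U_a$ replaced by $1_{t\notin B}U_a$. Then $\|f-u_a\|_2\lesssim\Lambda^C|B|^{1/2}$. The sum defining $f$ has at most one nonzero term at each point, so a change of variables gives (ii).

For (iii), let $W=\Phi(\{(t,y):t\in I_1\setminus B,\ \lambda^{1/2}y\in\mathcal E_t\})$. For large $C_1$ we have $|B|\leq|I_1|/2$, and the cutoff equals $1$ on this set. Thus
\[
\vol W\lesssim\lambda^{-d/2}|I_1|\sup_{I_1}w,
\qquad
\|F\|_{L^2(W)}\geq\|u_a\|_{L^2(W)}-\lambda^{-1/10}\gtrsim|I_1|^{1/2}.
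\]
H\"older's inequality on $W$ finishes the proof.
\end{proof}

\begin{proposition}\label{prop:transfer}
Let $\lambda=\Lambda^{C_1}$.
\begin{enumerate}
\item[(i)] Let $k\in C_c^\infty(\R)$ satisfy $\|k\|_1\lesssim1$, and let $a$ be admissible. Suppose that $a(\cdot-t)$ is supported in $I$ for all $t\in\supp k$, that $a$ and $k*a$ are separated, and that $|k*a|\geq1$ on an interval $I_1$ with $|I_1|\geq\Lambda^{-4}$. Then
\begin{equation}\label{eq:transferBR}
|I_1|^{1/p}\bigl(\sup_{I_1}w\bigr)^{1/p-1/2}
\lesssim\|\widehat k(P-\lambda)\|_{p\to p}\Bigl(\int|a|^pw^{1-p/2}\,dt\Bigr)^{1/p}.
\end{equation}
\item[(ii)] If $\sigma>\sigma_M(p)$, $T\geq1$, and $I\supset[-1,T+1]$, then
\begin{equation}\label{eq:transferLS}
\Bigl(\frac1T\int_0^T\Bigl(\frac{w(0)}{w(t)}\Bigr)^{p/2-1}dt\Bigr)^{1/p}\lesssim(\lambda T)^\sigma.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Take $f$ from Lemma~\ref{lem:beam}(ii), and let
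\[
F=\widehat k(P-\lambda)f=\int k(t)e^{-it(P-\lambda)}f\,dt.
\]
By part (i) of that lemma, $\|F-u_{k*a}\|_2\lesssim\lambda^{-1/9}$. Now apply part (iii) to $k*a$.

(ii) Since $\|\Sigma^{-1}\|+\|\Sigma'\|\lesssim\Lambda^2$, the function $w$ is constant up to a bounded factor on intervals of length $O(\ell)$, where $\ell=\Lambda^{-4}$. Let $a(t)=a_0(t/\ell)$, with $a_0$ a fixed bump function equal to $1$ on $[-1,1]$. All translates of $a$ are separated. Take $f$ from Lemma~\ref{lem:beam}(ii), and put $f_1=\beta(P/\lambda)f$, with $\beta$ as in Lemma~\ref{lem:multiplier}. Then
\[
\|f_1\|_p\lesssim\lambda^\kappa\ell^{1/p}w(0)^{1/p-1/2},
\qquad
\|f_1-u_a\|_2\lesssim\lambda^{-1/9}+\lambda^{-1}\|(P-\lambda)u_a\|_2\lesssim\lambda^{-1/9}.
\]
Parts (i) and (iii) of the lemma give $\|e^{-itP}f_1\|_p\gtrsim\lambda^\kappa\ell^{1/p}w(t)^{1/p-1/2}$ for $0\leq t\leq T$. Insert these bounds into \eqref{eq:sigma}.
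\end{proof}

\subsection{Polynomial growth of Jacobi fields}
The frequency in Proposition~\ref{prop:transfer} depends on the size of the Jacobi fields. To use the proposition over long times, we need an a priori bound for them.

\begin{lemma}\label{lem:growth}
Let $2<p<\infty$ and $K=8p/(p-2)$. If $\delta_M(p)<\frac{p-2}{4pC_1}$, then $L(T)\lesssim T^K$ for $T\geq1$.
\end{lemma}

\begin{proof}
We may assume that $T$ is large and that $L:=L(T)\geq T$. Choose $\gamma$ and $t_0\in[0,T]$ with $\|\mathcal M_\gamma(t_0)\|=L$. Take $A=0$, $I=[-2,T+2]$, and $\Lambda\sim L$.

By the Cartan decomposition of the symplectic group,
\[
\mathcal M_\gamma(t_0)=O_1\operatorname{diag}(D,D^{-1})O_2,
\]
where $O_1,O_2$ are orthogonal and symplectic, and $D$ is diagonal with entries at least $1$. In particular, $\det D\geq L$. Let $V$ be the Jacobi matrix whose Cauchy data at $t_0$ are the first $d$ columns of $O_1$. The Cauchy data of $VD$ at time $0$ are the first $d$ columns of $O_2^{-1}$, which are orthonormal. Hence $\Sigma\geq VD(VD)^T$, and so $w\geq L|\det V|$.

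The Cauchy data of $V$ at $t_0$ form an orthonormal basis of a Lagrangian subspace. For such data the zeros of $\det V$ are isolated. The set of all geodesics, frames, and data of this kind is compact. Thus there are $c\in(0,r_0/10)$, depending only on $M$, and $t_1\in[t_0,t_0+1]$ such that $|\det V|\geq c$ on $[t_1-c,t_1+c]$.

Fix $a_0,k_0$ supported in $[-c,c]$ with $k_0*a_0\geq1$ on $I_1=[-c/2,c/2]$. Put $a=a_0(\cdot-t_1)$ and $k=k_0(\cdot+t_1)$. Then $k*a=k_0*a_0$ and $\|\widehat k\|_*\lesssim T^2$, while $w\lesssim1$ on $I_1$. By \eqref{eq:transferBR} and \eqref{eq:multiplier} with $\delta=\frac{p-2}{4pC_1}$,
\[
1\lesssim\lambda^\delta T^2L^{1/p-1/2}\lesssim T^2L^{-(p-2)/(4p)}.\qedhere
\]
\end{proof}

\subsection{Collapsing rays}
This subsection is purely geometric.

\begin{definition}
A geodesic $\gamma$ is a \emph{collapsing ray} if it has no pair of conjugate points in $[0,\infty)$, if $\gamma'(0)$ is not a limit point of $\gamma'(t)$ as $t\to+\infty$, and if there is a Jacobi matrix $A_0$ along $\gamma$ with
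\[
A_0(0)=\Id,\qquad\int_0^\infty|\det A_0(t)|\,dt<\infty.
\]
\end{definition}

\begin{proposition}\label{prop:dichotomy}
A closed Riemannian $n$-manifold $N$ without a collapsing ray satisfies {\rm(i)--(iii)} of Theorem~\ref{thm:bochner}.
\end{proposition}

\begin{proof}
We may assume that $b_1(N)\geq1$. We project calibrated geodesics and the gradients $\nabla b$ to $N$.

\medskip\noindent
\textbf{Step 1. Every solution is $C^1$.}
Let $b$ be a solution, and let $\mathcal D\subset N$ be its set of differentiability, which has full measure. A differentiable semiconcave function is $C^1$, so we suppose that $\mathcal D\neq N$ and construct a collapsing ray.

For $t>0$, let
\[
G_t=\{\gamma(t):\gamma\text{ is calibrated}\}.
\]
These sets are compact and decrease with $t$. By Lemma~\ref{lem:kam}(ii), they lie in $\mathcal D$. Thus $E=N\setminus G_1$ is open and nonempty.

For $x\in\mathcal D$, the unique calibrated geodesic from $x$ is
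\[
F_t(x)=\exp_x(-t\nabla b(x)).
\]
Its velocity at time $t>0$ is $-\nabla b(F_t(x))$, so $F_t$ is injective on $\mathcal D$. Moreover,
\begin{equation}\label{eq:wandering}
F_t(E\cap\mathcal D)\subset G_t\setminus G_{t+1}.
\end{equation}
Indeed, if $F_t(x)=\gamma(t+1)$ with $\gamma$ calibrated, then the two geodesics have the same velocity there, and hence $x=\gamma(1)\in G_1$.

By Alexandrov's theorem \cite[Theorem~14.1]{Villani}, the field $\nabla b$ on $\mathcal D$ is differentiable at almost every $x$, with symmetric derivative $\nabla^2b(x)$. Since $|\nabla b|=1$, this derivative annihilates $\nabla b(x)$. At such a point, the Jacobian of $F_t$ is therefore $|\det A_x(t)|$, where $A_x$ is the Jacobi matrix with
\[
A_x(0)=\Id,\qquad A_x'(0)=-\nabla^2b(x)|_{\nabla b(x)^\perp}.
\]
The area formula applies to $F_t$ on the set of these points, since that set is a countable union of pieces on which $F_t$ is Lipschitz \cite[3.1.8 and 3.2.5]{Federer}. By injectivity and \eqref{eq:wandering},
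\[
\int_0^\infty\!\!\int_E|\det A_x(t)|\,dx\,dt
\leq\int_0^\infty(\vol G_t-\vol G_{t+1})\,dt\leq\vol N.
\]
Choose $x\in E$ with $\int_0^\infty|\det A_x|\,dt<\infty$. The geodesic $F_t(x)$ has no conjugate points for $t\geq0$, because its lift is minimizing. For $t\geq1$ it stays in the closed set $G_1$, which does not contain $x$. It is therefore a collapsing ray, a contradiction.

\medskip\noindent
\textbf{Step 2. The first Betti number.}
Let $b$ and $\tilde b$ be solutions in the same class, and fix a point $x$. After adding a constant, $b(x)=\tilde b(x)$. By Step~1 and Lemma~\ref{lem:kam}(iii), $\min(b,\tilde b)$ is differentiable at $x$. Hence $db(x)=d\tilde b(x)$. Thus each $c$ with $\alpha(c)=1$ determines a continuous closed form $\xi_c=db$ on $N$ of length one. This proves (i).

A $C^1$ solution of the eikonal equation is a viscosity solution, so $\xi_{-c}=-\xi_c$. The map $c\mapsto\xi_c(x)$ is also continuous. To see this, let $c_j\to c$. After normalization, a subsequence of the solutions converges locally uniformly to a solution in the class $c$. By uniform semiconcavity, the gradients converge at $x$.

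We have obtained a continuous odd map from a sphere of dimension $b_1(N)-1$ to the unit sphere in $T_x^*N$. By the Borsuk--Ulam theorem, $b_1(N)\leq n$, and the map is onto if $b_1(N)=n$. This proves (ii).

\medskip\noindent
\textbf{Step 3. The case of equality.}
Suppose that $b_1(N)=n$. We follow Burago and Ivanov \cite{BI}. Let $\mu$ be the normalized Liouville measure on $SN$. For almost every $v$, Birkhoff's theorem defines $\varrho(v)\in H_1(N;\R)$ by
\[
\langle c,\varrho(v)\rangle=\lim_{T\to\infty}\frac1T\int_0^T\omega_c(\phi_tv)\,dt.
\]
If $\alpha(c)=1$, we may replace $\omega_c$ by $\xi_c$. Thus $\langle c,\varrho\rangle$ is the orthogonal projection in $L^2(\mu)$ of the function $v\mapsto\xi_c(v)$ onto the flow-invariant functions.

By surjectivity in Step~2, every $v$ equals $-\nabla b$ for some solution $b$. Its geodesic is calibrated, so $\langle c,\varrho(v)\rangle=-1$ for the corresponding class. Hence $\alpha^*(\varrho)\geq1$ almost everywhere, where $\alpha^*$ is the dual norm.

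Apply John's theorem \cite{Ball} to the largest ellipsoid in the unit ball of $\alpha^*$. It gives classes $c_i$ and weights $m_i>0$ with
\[
\alpha(c_i)=1,\qquad\sum_im_i=n,\qquad
\alpha^*(z)^2\leq\sum_im_i\langle c_i,z\rangle^2\quad\text{for all }z.
\]
Consequently,
\[
1\leq\sum_im_i\int\langle c_i,\varrho\rangle^2\,d\mu
\leq\sum_im_i\int\xi_{c_i}(v)^2\,d\mu=\sum_i\frac{m_i}n=1.
\]
Equality holds throughout, so each continuous function $\xi_{c_i}(v)$ is invariant under the flow. Its primitive then satisfies $b_i(\exp_xv)=b_i(x)+\xi_{c_i}(v)$. Thus $b_i$ is smooth with zero Hessian, and $\xi_{c_i}$ is parallel. The $c_i$ span $H^1(N;\R)$, so $N$ has $n$ independent parallel forms and is flat.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bochner}}
Let $\sigma_M(p)<\sigma$, where $\sigma>0$ is small in terms of $n$ and $p$. By Lemmas~\ref{lem:multiplier} and~\ref{lem:growth}, $L(T)\lesssim T^K$. In polar coordinates, a ball of radius $r\geq1$ in the universal cover therefore has volume $O(r^{dK+1})$. Hence $\pi_1(M)$ has polynomial growth, and it is virtually nilpotent by Gromov's theorem \cite{Gromov}.

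By Proposition~\ref{prop:dichotomy}, it remains to exclude collapsing rays in finite covers of $M$. Such a ray projects to a geodesic of $M$ with the same Jacobi matrix $A_0$. For large $T$, take
\[
I=[-1,T+1],\qquad\nu=T^{dK+1},\qquad A=\nu A_0,\qquad\Lambda\sim T^{nK+1}.
\]
By \eqref{eq:classical},
\[
w(0)\geq\nu^d,\qquad w(t)\lesssim\nu^d\bigl(|\det A_0(t)|+T^{-1}\bigr).
\]
Since $\det A_0$ is integrable, $w(t)\lesssim w(0)/T$ on at least half of $[0,T]$. Now \eqref{eq:transferLS} gives
\[
T^{\frac12-\frac1p}\lesssim T^{\sigma(C_1(nK+1)+1)}.
\]
For small $\sigma$, this fails as $T\to\infty$.\qed

\subsection{Proof of Theorem~\ref{thm:gap}}
Let $\delta_M(p)<\delta$, where $\delta>0$ is small in terms of $n$ and $p$. Again $L(T)\lesssim T^K$.

\medskip\noindent
\textbf{The case $n\geq3$.}
Suppose that $R(0)$ is not a multiple of the identity for some geodesic. Choose an orthonormal basis $e_1,\dots,e_d$ with $R(0)e_1\cdot e_2\neq0$. As in Bourgain's example \cite{Bourgain}, we build a family of geodesics that focuses to higher order than is possible in $\R^n$. Let $A_0$ have the columns
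\[
Xe_1,\quad Ye_1,\quad Ye_3,\quad\dots,\quad Ye_d.
\]
Since $X=\Id-\frac{t^2}2R(0)+O(t^3)$ and $Y=t\,\Id-\frac{t^3}6R(0)+O(t^4)$, we have
\[
Ye_1-tXe_1=\tfrac13t^3R(0)e_1+O(t^4).
\]
Therefore
\[
\det A_0(t)=\tfrac13\bigl(R(0)e_1\cdot e_2\bigr)t^n+O(t^{n+1}).
\]

Fix $0<\tau<r_0/10$ such that $\det A_0\neq0$ on $[\tau,2\tau]$. Fix $a$ supported in $[\tau,2\tau]$ and $k$ supported in $[-2\tau,-\tau]$ with $k*a\geq1$ near $0$. For large $\nu$, take
\[
I=[-1,1],\qquad A=\nu A_0,\qquad\Lambda\sim\nu,\qquad I_1=[0,\nu^{-1/n}].
\]
By \eqref{eq:classical}, $w\gtrsim\nu^d$ on $\supp a$ and $w\lesssim\nu^{d-1}$ on $I_1$. Thus \eqref{eq:transferBR} and \eqref{eq:multiplier} give
\[
\nu^{\frac12-\frac1p-\frac1{np}}\lesssim\nu^{C_1\delta}.
\]
The exponent on the left is positive because $p>2+2/n$. For small $\delta$ this is a contradiction.

It follows that all planes through a given tangent vector have the same sectional curvature. Since $n\geq3$, the sectional curvature depends only on the base point, and by Schur's lemma it is constant. It is nonnegative because $L(T)$ grows polynomially.

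\medskip\noindent
\textbf{The case $n=2$.}
Here $p>3$, and by monotonicity we may assume that $p\leq4$. Suppose that $M$ is not flat. Let $N$ be $M$ or its orientable double cover. Then $b_1(N)\geq2$, so Proposition~\ref{prop:dichotomy} provides a collapsing ray in $N$.

Its projection $\gamma$ to $M$ is again a collapsing ray. Only the condition on limit points needs checking. Let $v\in SN$ be the initial vector, let $\Omega(v)$ be its forward limit set, and let $\iota$ be the deck involution. If the condition failed in $M$, we would have $\iota v\in\Omega(v)$. Then $v\in\Omega(\iota v)\subset\Omega(v)$, which is false.

\emph{Separation.} The geodesic $\gamma$ is not closed, and
\[
\inf_{t\geq r_0}\dist(\gamma'(t),\gamma'(0))>0.
\]
Let $s,t\in I=[-2T,2T]$ with $t-s\geq r_0$. Applying $\phi_{-s}$, we get $\dist(\gamma'(t),\gamma'(s))\gtrsim L(2T)^{-1}$. The map $\phi_{(s-t)/2}$ sends $\gamma'(t)$ and $-\gamma'(s)$ to opposite unit vectors, so $\dist(\gamma'(t),-\gamma'(s))\gtrsim L(2T)^{-1}$ as well. Thus, for a suitable $\Lambda\sim T^K$, every function supported in $I$ is separated.

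\emph{Quadratic spreading.} The Jacobi matrix $A_0$ is now a scalar function $J$. It has at most one zero in $[0,\infty)$, so $J\neq0$ on some $[t_0,\infty)$. Let $h(t)=\int_{t_0}^tJ^{-2}$. By H\"older's inequality,
\[
t-t_0\leq\Bigl(\int_{t_0}^\infty|J|\Bigr)^{2/3}h(t)^{1/3},
\]
so $h(t)\gtrsim t^3$ for large $t$.

Take $A=0$, so that $w=(X^2+Y^2)^{1/2}$. The function $Jh$ solves the Jacobi equation on $[t_0,\infty)$, and hence $|Jh|\lesssim w$ there. For large $T$,
\[
\int_{T/2}^Tw^{-2}\,dt\lesssim\int_{T/2}^T\frac{h'}{h^2}\,dt\leq\frac1{h(T/2)}\lesssim T^{-3}.
\]
Since $0<(p-2)/4\leq1$, H\"older's inequality gives
\begin{equation}\label{eq:spreading}
\int_{T/2}^Tw^{1-p/2}\,dt\lesssim T\cdot(T^{-4})^{(p-2)/4}=T^{3-p}.
\end{equation}

\emph{Conclusion.} Fix $a_0$ supported in $[\frac12,1]$ and $k_0$ supported in $[-2,0]$ with $k_0*a_0\geq1$ near $0$. Put
\[
a(t)=a_0(t/T),\qquad k(t)=T^{-1}k_0(t/T).
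\]
For large $T$, we have $k*a\geq1$ on $I_1=[0,1]$, where $w\lesssim1$. Also $\widehat k(P-\lambda)=\widehat{k_0}(T(P-\lambda))$. By \eqref{eq:transferBR}, \eqref{eq:multiplier}, and \eqref{eq:spreading},
\[
1\lesssim(\lambda T)^\delta T^{\frac3p-1}\lesssim T^{(C_1K+1)\delta+\frac3p-1}.
\]
Since $p>3$, this is impossible for small $\delta$.\qed

\section{Sufficiency: proof of Theorem~\ref{thm:sufficiency}}\label{sec:sufficiency}

Throughout this section $p=p_n\leq4$, and $\varepsilon>0$ is arbitrary. We may assume that $\lambda$ is large, since for bounded $\lambda$ the functions in \eqref{eq:sigma} lie in a fixed finite-dimensional space. In positive curvature we rescale the metric and lift to the unit sphere $S^n$. Put $\rho=(n-1)/2$, and let
\[
Q=\begin{cases}
P,&M\text{ flat},\\
\sqrt{P^2+\rho^2},&M=S^n.
\end{cases}
\]

\noindent
\textbf{Step 1. The cosine propagator.}
We rescale \eqref{eq:euclid} to the intervals $[2^{-j}T,2^{1-j}T]$, $j\geq1$, and sum. Using $\|F\|_{L^p_\varepsilon}\lesssim\|F\|_p^{1-\varepsilon}\|F\|_{W^{1,p}}^\varepsilon$, we obtain
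\begin{equation}\label{eq:euclidcos}
\Bigl(\frac1T\int_{-T}^T\|\cos(t\sqrt{-\Delta})F\|_p^p\,dt\Bigr)^{1/p}
\lesssim\|F\|_p^{1-\varepsilon}\bigl(\|F\|_p+T\|\nabla F\|_p\bigr)^\varepsilon.
\end{equation}
We claim that, for all $T>0$ and $f=1_{[0,2\lambda]}(P)f$,
\begin{equation}\label{eq:cos}
\Bigl(\frac1T\int_{-T}^T\|\cos(tQ)f\|_p^p\,dt\Bigr)^{1/p}\lesssim(1+\lambda T)^\varepsilon\|f\|_p.
\end{equation}
Such functions satisfy Bernstein's inequality $\|\nabla f\|_p\lesssim\lambda\|f\|_p$.

Suppose that $M$ is flat, and let $r=1+T+\operatorname{diam}M$. Lift $f$ to $\R^n$ and multiply it by a cutoff at scale $r$ that equals $1$ on the ball of radius $3r$. Call the result $F$. By finite speed of propagation, $\cos(t\sqrt{-\Delta})F$ is the lift of $\cos(tP)f$ on the ball of radius $2r$ for $|t|\leq T$. This ball contains $\gtrsim r^n$ fundamental domains, and $\supp F$ meets $\lesssim r^n$ of them. Hence \eqref{eq:euclidcos} gives \eqref{eq:cos}.

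On the sphere we use the Penrose transform. A similar change of variables is used for hyperbolic space in \cite{Hyperbolic}. In polar coordinates $(\theta,\omega)$, set
\[
\Omega=\cos t+\cos\theta,\qquad t'=\frac{\sin t}\Omega,\qquad x'=\frac{\sin\theta}\Omega\,\omega.
\]
This maps $\{|t|+\theta<\pi\}$ conformally onto Minkowski space. If $(\partial_t^2+Q^2)u=0$, then $\Omega^\rho u$ solves the Euclidean wave equation in $(t',x')$, and evenness in time is preserved.

By a partition of unity, we may replace $f$ by $\chi f$, where $\chi$ is supported in $\{\theta\leq\frac12\}$. For $|t|\leq\frac12$, the solution is then supported in $\{\theta\leq1\}$. In this region $\Omega\sim1$, $|t'|\lesssim|t|$, and the Jacobian of the transform is comparable to $1$. Thus \eqref{eq:euclidcos} gives \eqref{eq:cos} for $T\leq\frac12$.

Next, take the $L^p$ average over $s,t\in[0,T]$ of the identity
\[
\cos((t+s)Q)f=2\cos(tQ)\cos(sQ)f-\cos((t-s)Q)f.
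\]
The distribution of $t+s$ has density $\gtrsim1/T$ on $[T/2,3T/2]$. Hence \eqref{eq:cos} for $T$ implies it for $3T/2$, with $2\varepsilon$ in place of $\varepsilon$. Finitely many steps reach $T=2\pi$. The spectrum of $Q$ is $\{j+\rho:j=0,1,\dots\}$, so $\cos(tQ)$ has period $4\pi$, and \eqref{eq:cos} follows for all $T$.

\medskip\noindent
\textbf{Step 2. The half-wave propagator.}
Let $f=1_{[\lambda/2,2\lambda]}(P)f$, and let $\eta\in C_c^\infty((0,\infty))$ equal $1$ on $[\frac14,4]$. Then
\[
e^{itQ}f=\frac1\pi\int\lambda\widehat\eta(\lambda s)\cos((t+s)Q)f\,ds.
\]
For $T\geq1/\lambda$, apply \eqref{eq:cos} with $T+|s|$ in place of $T$, and use the rapid decay of $\widehat\eta$. For $T<1/\lambda$, the operators $e^{itQ}\eta(Q/\lambda)$, $0\leq t\leq T$, are uniformly bounded smooth multipliers. In both cases,
\begin{equation}\label{eq:halfQ}
\Bigl(\frac1T\int_0^T\|e^{itQ}f\|_p^p\,dt\Bigr)^{1/p}\lesssim(1+\lambda T)^\varepsilon\|f\|_p.
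\end{equation}
This proves the theorem for flat manifolds.

\medskip\noindent
\textbf{Step 3. Removing the spectral shift on the sphere.}
The operator $P-Q$ is pseudodifferential of order $-1$. It is bounded on $L^p$ and commutes with $Q$, so $e^{is(P-Q)}$ is uniformly bounded for $|s|\leq2\pi$. Hence \eqref{eq:halfQ} implies \eqref{eq:sigma} with $\sigma=\varepsilon$ for $T\leq2\pi$.

For $T\geq2\pi$, the same bound gives
\begin{equation}\label{eq:twoparameter}
\begin{aligned}
\int_0^T\|e^{itP}f\|_p^p\,dt
&\lesssim\int_{-T}^T\int_0^{2\pi}\|e^{i(t+s)P}f\|_p^p\,ds\,dt\\
&\lesssim\int_{-T}^T\int_0^{2\pi}\|e^{isQ}e^{itP}f\|_p^p\,ds\,dt.
\end{aligned}
\end{equation}
Write $f=\sum_{j\sim\lambda}f_j$, where $f_j$ is a spherical harmonic of degree $j$. Then $Pf_j=h(j+\rho,\rho)f_j$, where $h(\xi)=\sqrt{\xi_1^2-\xi_2^2}$.

The function $h$ is homogeneous of degree one, and its Hessian has rank one on the sector $|\xi_2|<\xi_1/2$. Let $\psi$ be a smooth cutoff with compact support in this sector, equal to $1$ near $[\frac14,4]\times\{0\}$. The planar local smoothing theorem \cite{GLMX} gives\[
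\|e^{ith(D)}\psi(D/\lambda)G\|_{L^4(\R^2\times[-1,1])}\lesssim\lambda^\varepsilon\|G\|_4.
\]
By scaling and interpolation with $L^2$,
\[
\frac1T\int_{-T}^T\|e^{ith(D)}\psi(D/\lambda)G\|_p^p\,dt\lesssim(\lambda T)^{\varepsilon p}\|G\|_p^p.
\]
Apply this to
\[
G(x)=\varphi(x/\nu)\sum_{j\sim\lambda}c_je^{i((j+\rho)x_1+\rho x_2)},
\]
where $\varphi\neq0$ is a Schwartz function. Divide by $\nu^2$ and let $\nu\to\infty$. This is de Leeuw's transference argument, and it yields
\[
\frac1T\int_{-T}^T\int_0^{2\pi}\Bigl|\sum_jc_je^{i(js+th(j+\rho,\rho))}\Bigr|^pds\,dt
\lesssim(\lambda T)^{\varepsilon p}\int_0^{2\pi}\Bigl|\sum_jc_je^{ijs}\Bigr|^pds.
\]
Take $c_j=f_j(x)$ and integrate over $x\in S^n$. With \eqref{eq:twoparameter} and \eqref{eq:halfQ}, we conclude that
\[
\frac1T\int_0^T\|e^{itP}f\|_p^p\,dt
\lesssim(\lambda T)^{\varepsilon p}\int_0^{2\pi}\|e^{isQ}f\|_p^p\,ds
\lesssim(\lambda T)^{2\varepsilon p}\|f\|_p^p.
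\]
Since $\varepsilon$ is arbitrary, $\sigma_M(p_n)=0$.\qed

\end{document}
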